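# Rank one sheaves on threefolds and Diophantine equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take the generating function of topological Euler characteristics of Hilbert schemes of curves in a fixed class on a smooth projective threefold, and divide by the contribution of points. Li and Qin conjectured that the quotient is a rational function. Gholampour and Kool expected the same for stable sheaves of every rank. We disprove the Li–Qin conjecture by proving a universality theorem. After an algebraic change of variable, the series counting the positive solutions of any Diophantine equation is a $\mathbb Q(q)$-linear combination of such quotients on a rational threefold. Consequently some of these quotients satisfy no algebraic differential equation, and the linear relations between them are undecidable.

The proof uses stable pairs on rational curves of multiplicity 11 which meet moving cuspidal curves. The irrationality comes from the zeros of a generating function of cylindric partitions.

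## 1. Introduction

Fix a smooth projective complex threefold $X$ and a class $\beta\in H_2(X,\mathbb Z)$. Let $I_n(X,\beta)$ be the Hilbert scheme of subschemes $Z\subset X$ of dimension $\le 1$ with $[Z]=\beta$ and $\chi(\mathcal O_Z)=n$. With $e(\cdot)$ the topological Euler characteristic and $\mathsf M(q)=\prod_{n\ge1}(1-q^n)^{-n}$, put
$$
Z_{X,\beta}(q):=\frac{\sum_n e\big(I_n(X,\beta)\big)\,q^n}{\mathsf M(q)^{e(X)}} .
$$
W.-P. Li and Z. Qin conjectured that this is always a rational function [LQ, Conj. 1.1]. This is the topological counterpart of the rationality conjecture of Donaldson–Thomas theory [MNOP].

A. Gholampour and M. Kool [GK, Sect. 1] expected more generally that
$$
\frac{\sum_{c_3}e\big(M^H_X(r,c_1,c_2,c_3)\big)\,q^{c_3}}{\mathsf M(q^{-2})^{re(X)}}\tag{1}
$$
is rational, where $M_X^H$ is the moduli space of $\mu_H$-stable torsion free sheaves. If $H^1(\mathcal O_X)=0$ and $(r,c_1,c_2)=(1,0,\beta)$, then (1) equals $q^{\beta\cdot c_1(X)}Z_{X,\beta}(q^{-2})$.

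We show that the series $Z_{X,\beta}$ encode all Diophantine equations. For $f\in\mathbb Z[t_1,\dots,t_N]$, let $\|f\|$ be the sum of the degrees of its monomials, and set
$$
\Theta_f(t):=\sum_{m\in\mathbb Z_{>0}^N,\ f(m)=0}t^{m_1+\dots+m_N}.
$$

**Theorem 1.1.** *There is a non-zero series $\rho\in q\,\mathbb Q[[q]]$, algebraic over $\mathbb Q(q)$, with the following property. For every integer polynomial $f$ and every $k>2\|f\|$, there are a smooth projective rational threefold $X$, classes $\beta_1,\dots,\beta_l\in H_2(X,\mathbb Z)$ and $R_1,\dots,R_l\in\mathbb Q(q)$ such that*
$$
\sum_{i=1}^l R_i(q)\,Z_{X,\beta_i}(q)=\Theta_f\big(\rho(q)^k\big).
$$
*The threefold is defined over $\overline{\mathbb Q}$, and $X,\beta_i,R_i$ can be computed from $f$ and $k$.*

For instance, $f=t_2-t_1^2$ produces the theta series $\sum_{m\ge1}\rho^{k(m^2+m)}$. The Pell equation gives the following.

**Theorem 1.2.** *There are a smooth projective rational threefold $X$ and a class $\beta$ such that $Z_{X,\beta}$ satisfies no algebraic differential equation over $\mathbb Q(q)$. In particular the Li–Qin conjecture is false, and (1) need not be rational for $r=1$.*

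**Theorem 1.3.** *No algorithm decides, given a smooth projective rational threefold $X$ over $\overline{\mathbb Q}$, classes $\beta_i$ and polynomials $R_i\in\mathbb Z[q]$, whether $\sum_iR_iZ_{X,\beta_i}$ is zero. No algorithm decides whether this sum is rational.*

### The known cases

Let $P_n(X,\beta)$ be the moduli space of Pandharipande–Thomas stable pairs [PT]. A stable pair is a pure 1-dimensional sheaf together with a section whose cokernel is 0-dimensional. J. Stoppa and R. P. Thomas [ST] proved, for every smooth projective threefold, that
$$
Z_{X,\beta}(q)=\sum_n e\big(P_n(X,\beta)\big)\,q^n .\tag{2}
$$
We use this description throughout.

Li and Qin verified their conjecture for the fibre class of a Zariski locally trivial fibration of $X$ in curves. For toric threefolds it follows from the vertex formula of [ORV]. For Calabi–Yau threefolds it is a theorem of Y. Toda [Tod1, Tod2], and T. Bridgeland proved the version weighted by the Behrend function [Bri]. In any rank, Gholampour and Kool showed that sheaves with at most 0-dimensional singularity set contribute a Laurent polynomial to (1) [GK, Thm. 1.3]. Hilbert schemes of points on a fixed reduced curve also have rational generating functions [BRV]. Our results do not affect the rationality conjecture for *virtual* invariants; see [AJ] for recent progress on it.

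### The proof

In Section 2 we deduce Theorems 1.2 and 1.3. We then construct modifications of $\mathbb P^1\times\mathbb P^2$ containing rigid horizontal curves of multiplicity 11 and reduced vertical curves, each of which slides freely along $\mathbb P^1$. A horizontal curve contributes a function of the positions of the vertical curves meeting it. The integrals of products of these functions lie in the span of the $Z_{X,\beta}$.

In Section 3 we compute these functions. A $\mathbb C^*$-action reduces us to thickenings of the form $y^2=c\,x^3$, where $c$ is a rational function on $\mathbb P^1$. Their count is governed by a series $W(q,z)$ of cylindric partitions. The key point is that $W$ has zeros on both sides of its annulus of convergence.

In Section 4 we use these zeros to detect the relation $u=s^m$ for all $m$ at once. We also detect every algebraic relation between positions. Together these encode integer arithmetic.

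Stable pairs on a thickened rational curve meeting a plane singularity were studied in the Calabi–Yau setting in [DHS, Mau]. The description of torus fixed pairs on local curves by reverse plane partitions is in [Mon], and cylindric partitions were introduced in [GeK]. Building arithmetic from a few elementary relations is the method behind Mnëv's universality theorem, on which [Vak] and [BB] rest. As in [BB], our universality statement concerns a linear span.

**Remark 1.4.** The proof of Theorem 1.2 produces a finite list of classes containing a counterexample, without saying which member it is. The argument separates torus fixed components by varying the degree of $K_X$ on the horizontal curves. This is impossible on a Calabi–Yau threefold, in agreement with Toda's theorem.

**Notation.** We write $\operatorname{val}$ for the order in $q$, extended to Puiseux series, and $\mathbf 1(\cdot)$ for the indicator of a condition. A function with values in $\mathbb Q((q))$ is *constructible* if its order is bounded below and each coefficient is constructible.

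All integrals are with respect to the Euler characteristic. They satisfy Fubini's theorem for constructible maps (see [GK, Sect. 2.1]), and the integral of a $\mathbb C^*$-invariant function equals its integral over the fixed locus. The maps between moduli spaces used below are constructible by generic flatness.

## 2. Consequences and reduction to a local curve

We first deduce Theorems 1.2 and 1.3 from Theorem 1.1. We then reduce Theorem 1.1 to a statement about rank 2 bundles over $\mathbb P^1$.

### 2.1. Consequences

Let $\theta:=\Theta_{t_1^2-2t_2^2-1}$. Then $\theta(t)=\sum_{j\ge1}t^{n_j}$ with $n_j=c\epsilon^j+\bar c\epsilon^{-j}$. Here $\epsilon=3+2\sqrt2$, $c=(2+\sqrt2)/4$, and the bar is conjugation in $\mathbb Q(\sqrt2)$. The following is a gap theorem of the kind proved in [LR].

**Lemma 2.1.** *The series $\theta$ satisfies no algebraic differential equation over $\mathbb Q(t)$.*

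*Proof.* Fix $d$ and a bound on $|l|,|l'|$. We claim that if $j_1$ and all $j_{\nu+1}-j_\nu$ are large, then
$$
l+n_{j_1}+\dots+n_{j_d}=l'+n_{i_1}+\dots+n_{i_{d'}},\qquad d'\le d,
$$
forces the $i$'s to be a permutation of the $j$'s.

Otherwise take a sequence of counterexamples. After passing to a subsequence, each index and each difference of indices is constant or tends to $\pm\infty$. Group the indices into clusters with constant differences. A cluster near $j\to\infty$ contributes $\lambda\epsilon^j+\bar\lambda\epsilon^{-j}$ to the difference of the two sides, for a fixed $\lambda\in\mathbb Q(\sqrt2)$. This is either zero or dominates all lower clusters. Working downwards, every unbounded cluster contributes zero. The $j_\nu$ lie in distinct clusters, so each of these $d$ clusters contains exactly one $i$, and that $i$ equals $j_\nu$. This proves the claim.

Suppose $P(t,\theta,\delta\theta,\dots,\delta^r\theta)=0$, where $\delta=t\,d/dt$ and $P\neq0$ has degree $d$ in its last $r+1$ variables. Choose $l$ such that the degree $d$ part of $P$ has a non-zero coefficient of $t^l$. In that coefficient replace each $\prod_\nu\delta^{r_\nu}\theta$ by $\sum_{\sigma\in S_d}\prod_\nu X_{\sigma(\nu)}^{r_\nu}$. This gives a polynomial $Q\ne0$. By the claim, $Q(n_{j_1},\dots,n_{j_d})=0$ for all widely spaced $j_\nu$. These points are Zariski dense, a contradiction. ∎

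*Proof of Theorem 1.2.* The differentially algebraic elements of $\mathbb Q((q))$ form a field containing $\mathbb Q(q)$. If the theorem were false, Theorem 1.1 would make $\theta(\rho^k)$ differentially algebraic. Put $t=\rho^k$. The field generated by $q$, $t$ and all $q$-derivatives of $\theta(t)$ would have finite transcendence degree. By the chain rule it contains all $t$-derivatives of $\theta$, which contradicts Lemma 2.1. ∎

*Proof of Theorem 1.3.* The series $\Theta_f(\rho^k)$ vanishes if and only if $f$ has no zero in positive integers. This is undecidable [Mat], and clearing denominators in Theorem 1.1 gives the first statement.

The product $\Theta_f\theta$ is the series attached to $f^2+(t^2-2t'^2-1)^2$, with two new variables $t,t'$. Since $\theta(\rho^k)$ is irrational, $\Theta_f(\rho^k)$ vanishes if and only if both $\Theta_f(\rho^k)$ and $(\Theta_f\theta)(\rho^k)$ are rational. This gives the second statement. ∎

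### 2.2. Reduction to a local curve

A *test curve* is either the line $L=\{x=0\}$ or a cusp $K_u=\{y^2=ux^3\}$, $u\ne0$. For a test curve $K$, let $\widehat{\mathcal O}_K$ be its complete local ring at the origin and $\mathcal M_K$ the fraction field. The index of a fractional ideal $J\subset\mathcal M_K$ is
$$
\operatorname{ind}J:=\dim J/(J\cap\widehat{\mathcal O}_K)-\dim\widehat{\mathcal O}_K/(J\cap\widehat{\mathcal O}_K).
$$
Let $V$ be a $\mathbb C[[x,y]]$-module of finite length and $g\in V$. We say that $J$ *fits* $(V,g)$ if there is a homomorphism $\phi:V\to\mathcal M_K/J$ with $\phi(g)=1$. Define
$$
\omega_K(V,g):=\int_{J\text{ fits }(V,g)}q^{\operatorname{ind}J}\,de .
$$
Such a $J$ contains the image of $\operatorname{Ann}V$. Hence the index is bounded below, and for each index the $J$'s form a family of finite type.

Let $D=D_+-D_-$ be a divisor on $\mathbb P^1$, split into its positive and negative parts, and let $k\ge0$. Put
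$$
D_x=D_++D_-+2k\infty,\qquad D_y=D_++2D_-+3k\infty .
$$
Then $3D_x-2D_y=D$ and $D_x\le D_y\le2D_x$. Our local curve is
$$
Y_{D,k}:=\operatorname{Spec}_{\mathbb P^1}\bigoplus_{a,b\ge0}\mathcal O(aD_x+bD_y)\,x^ay^b,
$$
with zero section $C$. Away from $\Sigma_D:=\operatorname{Supp}D\cup\{\infty\}$ it is the trivial bundle with fibre coordinates $x,y$.

Fix pairwise distinct test curves $K^1,\dots,K^l$. For distinct $p_1,\dots,p_l\notin\Sigma_D$, define
$$
\Phi_{D,k}(p_1,\dots,p_l):=\int_{(G,g)}q^{\chi(G)}\prod_{i=1}^l\omega_{K^i}(G|_{p_i},g)\,de .
$$
The integral is over stable pairs on $Y_{D,k}$ with cycle $11\,C$, and $G|_p$ is the restriction to the fibre over $p$. We extend $\Phi_{D,k}$ by zero to $\mathbb A^l$.

Let $\mathbb C^*$ act with $\deg x=2$ and $\deg y=3$. The test curves are invariant, so the integrand is invariant too. Writing $t$ for the coordinate on $\mathbb P^1$, a fixed pair consists of:

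- a homogeneous ideal $I\subset\mathbb C(t)[x,y]$ of colength 11;
- vector bundles $G_j$ on $\mathbb P^1$ with generic fibres $(\mathbb C(t)[x,y]/I)_j$, such that $1\in H^0(G_0)$, $xG_j(D_x)\subset G_{j+2}$ and $yG_j(D_y)\subset G_{j+3}$.

Its *weight* is $w=\sum_jj\operatorname{rk}G_j$. The operation $G_j\mapsto G_j(j\infty)$ identifies the fixed pairs on $Y_{D,k}$ with those on $Y_{D,k+1}$. It preserves the factors $\omega$ and raises $\chi$ by $w$. Therefore
$$
\Phi_{D,k}=\sum_wq^{kw}\,\Phi^w_D,\tag{3}
$$
where the sum is finite and $\Phi_D^w$ is the contribution of weight $w$ for $k=0$.

Call a function on $\mathbb A^N$ *admissible* if it is a $\mathbb Q(q)$-linear combination of functions
$$
(s_1,\dots,s_N)\longmapsto\int_{(s_{N+1},\dots,s_{N'})\in\mathbb A^{N'-N}}F_1\cdots F_m\,de,
$$
where each factor has one of the forms
$$
\mathbf 1(s_j=a),\qquad \mathbf 1(s_j=s_{j'}),\qquad \Phi^{65}_D(s_{j_1},\dots,s_{j_l}).
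$$
The points $a$, the divisors $D$ and the test curves may vary from factor to factor, but must be defined over $\overline{\mathbb Q}$. Admissible functions are closed under sums, products, integration over a variable, and evaluation of a variable at a point of $\overline{\mathbb Q}$. For $N=0$ we speak of *admissible constants*.

**Proposition 2.2.** *Every admissible constant equals $\sum_iR_iZ_{X,\beta_i}$ for some smooth projective rational threefold $X$ over $\overline{\mathbb Q}$, classes $\beta_i$ and $R_i\in\mathbb Q(q)$. These can be computed from an expression for the constant.*

*Proof.* **Step 1: Reduction to distinct positions.** Stratify the domain of integration according to which coordinates coincide. This reduces us to an integral
$$
\int_U\ \prod_{j\in B}\mathbf 1(s_j=a_j)\ \prod_{i=1}^M\Phi^{65}_{D_i}\big((s_j)_{j\in A_i}\big)\,de,\tag{4}
$$
where $A_i,B\subset\{1,\dots,N\}$. Here $U\subset\mathbb A^N$ is the locus where the $s_j$ are distinct and $s_j\notin\Sigma_{D_i}$ whenever $j\in A_i$. Let $K^{ij}$ be the test curve attached to $s_j$ in the $i$-th factor.

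**Step 2: The threefold.** Choose distinct points $P_1,\dots,P_M\in\mathbb P^2$, with affine coordinates $x,y$ centred at each. Choose general plane curves $\Gamma_1,\dots,\Gamma_N$ of large degree, subject to the condition that $\Gamma_j$ agrees with $K^{ij}$ to high order at $P_i$ whenever $j\in A_i$. By Bertini's theorem, $\Gamma_j$ is irreducible, misses the other $P_i$, and is smooth elsewhere. Any two of these curves cross transversally at some point $Q_{jj'}\notin\{P_i\}$ lying on no third curve.

For fixed $i$, the union of the $K^{ij}$ is reduced. By Tougeron's implicit function theorem [Tou], a reduced plane curve germ and a sufficiently close approximation differ by a formal coordinate change congruent to the identity modulo $(x,y)^4$. Distinct test curves are distinguished by their 3-jets. So there are formal coordinates at $P_i$, tangent to $x,y$, in which $\Gamma_j=K^{ij}$ for all $j\in A_i$.

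Blow up enough general points on each $\Gamma_j$ to make the intersection matrix of the strict transforms negative definite. Call the resulting surface $S$. The divisor $\sum_j\Gamma_j$ is then the only effective divisor in its class.

Choose integers $k_i>\sum_j\deg\Gamma_j$. For $a\in\Sigma_{D_i}$ let $\tau$ be a local parameter at $a$, and let $D_x,D_y$ be the divisors attached to $(D_i,k_i)$. At $(a,P_i)\in\mathbb P^1\times S$, make the weighted blow-up with weights $(1,D_x(a),D_y(a))$ in $(\tau,x,y)$. The chart with coordinates $(\tau,\tau^{-D_x(a)}x,\tau^{-D_y(a)}y)$ is smooth. By further blow-ups over the same points and outside these charts, resolve the singularities and make the ideal $(\tau^{k_i},x,y)$ at $(\infty,P_i)$ invertible, equal to $\mathcal O(-E_i)$. We obtain a smooth projective threefold $\varpi:X\to\mathbb P^1\times S$.

Let $C_i$ be the strict transform of $\mathbb P^1\times\{P_i\}$. Its formal neighbourhood is that of $C\subset Y_{D_i,k_i}$. Since $D_x\le D_y\le2D_x$, the formal coordinate change at $P_i$ lifts to this neighbourhood. Define
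$$
\gamma_s:=11\sum_iC_i+\sum_j\{s_j\}\times\Gamma_j\qquad(s\in U),
$$
and let $\beta$ be the class of these cycles.

**Step 3: The cycles of class $\beta$.** Let $\gamma$ be effective of class $\beta$, and let $m_i$ be the multiplicity of $C_i$ in it. Let $H$ be the pull-back of a line in $\mathbb P^2$.

Every irreducible curve $C'\ne C_i$ satisfies $E_i\cdot C'\le H\cdot C'$. If $C'$ is contracted by $\varpi$, this holds because $-E_i$ is $\varpi$-nef. Otherwise, $E_i\cdot C'$ is at most the total order of vanishing along $C'$ of a general linear form in $x,y$. Hence
$$
11k_i=E_i\cdot\gamma\le m_ik_i+\sum_j\deg\Gamma_j,
$$
so $m_i\ge11$. The effective cycle $\varpi_*(\gamma-11\sum_i C_i)$ has degree zero over $\mathbb P^1$, and it projects to $\sum_j\Gamma_j$ on $S$. It therefore equals $\sum_j\{s_j\}\times\Gamma_j$ for a unique $s\in(\mathbb P^1)^N$, which we call the *position* of $\gamma$. If $s\in U$, then $\gamma-\gamma_s$ is effective of class zero, so $\gamma=\gamma_s$.

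Let $\zeta(s)$ be the generating function of Euler characteristics of stable pairs of class $\beta$ and position $s$. By (2), $Z_{X,\beta}=\int\zeta\,de$.

**Step 4: The pairs over $U$.** Let $s\in U$, and let $\Gamma$ be the disjoint union of the curves $\{s_j\}\times\Gamma_j$. Write $\mathcal M$ for its sheaf of rational functions.

Given a stable pair with sheaf $F$ and cycle $\gamma_s$, let $J\subset F$ be the maximal subsheaf supported on $\Gamma$. The quotient $G=F/J$, with the induced section $g$, is a stable pair with cycle $11\sum_iC_i$. Localizing at the generic points of $\Gamma$ gives a map $F\to\mathcal M$ which sends the section to $1$. It embeds $J$ as a fractional ideal and induces $\phi:G\to\mathcal M/J$ with $\phi(g)=1$.

Conversely, any such $(G,g,J,\phi)$ defines the stable pair $F=G\times_{\mathcal M/J}\mathcal M$ with section $(g,1)$. These constructions are mutually inverse, and $\chi(F)=\chi(G)+\chi(J)$.

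For fixed $(G,g,J)$, the set of possible $\phi$ is empty or an affine space. The stalks of $J$ can be chosen independently. At $(s_j,P_i)$ the condition is that $J$ fits $(G|_{s_j},g)$. At every other point the condition is $1\in J$. We obtain
$$
\zeta(s)=\prod_j\frac{q^{\chi(\mathcal O_{\Gamma_j})}}{(1-q)^{e(\Gamma_j\setminus\{P_1,\dots,P_M\})}}\ \prod_i\Phi_{D_i,k_i}\big((s_j)_{j\in A_i}\big)\qquad(s\in U).\tag{5}
$$

**Step 5: Restricting the positions.** Take any set $A'$ of pairs $\{j,j'\}$, any $B'\subset\{1,\dots,N\}$, and points $a'_j\in\mathbb P^1$ for $j\in B'$. Let $X'\to X$ be the blow-up of

- the curves $\mathbb P^1\times\{Q_{jj'}\}$ for $\{j,j'\}\in A'$;
- one general point of $\{a'_j\}\times\Gamma_j$ for each $j\in B'$.

Let $\beta'$ be the class over $\beta$ having degree 2 on the exceptional divisors of the first kind and degree 1 on those of the second kind. A contracted curve has negative degree on its own exceptional divisor and degree zero on the others. By Step 3, the effective cycles of class $\beta'$ are therefore exactly the strict transforms of the cycles of class $\beta$ with $s_j=a_j'$ for all $j\in B'$.

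Near the new centres these cycles are reduced. Passing to the strict transform changes nothing, except that it separates the branches of one node whenever $\{j,j'\}\in A'$ and $s_j=s_{j'}$. At a point of a reduced curve, a stable pair is an independent choice of a fractional ideal containing 1. The local series is $1+q/(1-q)^2$ at a node and $(1-q)^{-2}$ at two smooth points. Separating the branches also raises $\chi(\mathcal O)$ by one. With $\nu=q/(1-q+q^2)$ we find
$$
Z_{X',\beta'}=\int_{(\mathbb P^1)^N}\zeta(s)\prod_{j\in B'}\mathbf 1(s_j=a_j')\prod_{\{j,j'\}\in A'}\big(1+(\nu-1)\mathbf 1(s_j=s_{j'})\big)\,de .
$$
Since $\nu\ne1$, inclusion–exclusion expresses $\int_U\zeta\prod_{j\in B}\mathbf 1(s_j=a_j)\,de$ as a $\mathbb Q(q)$-linear combination of such series.

**Step 6: Conclusion.** Insert (3) into (5) and vary the $k_i$ independently. By the Vandermonde determinant, the term in which every weight equals 65 is a $\mathbb Q(q)$-linear combination of finitely many series $Z_{X',\beta'}$. Up to a non-zero rational factor, this term is (4).

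It remains to use a single threefold. Each $X'\to\mathbb P^1\times\mathbb P^2$ is an isomorphism outside the preimage of a finite subset of $\mathbb P^2$, which we take to contain the $P_i$. Move each configuration by a general projective transformation, so that its finite set avoids the finite sets and the curves $\Gamma_j$ of all the others. Let $\widetilde X$ be the result of making all the modifications at once.

The map $\widetilde X\to X'$ is an isomorphism near every effective cycle of class $\beta'$. An effective cycle in the pulled-back class is the lift of such a cycle plus an effective cycle of class zero, which must vanish. So the series is unchanged on $\widetilde X$.

All constructions in this proof can be carried out effectively over $\overline{\mathbb Q}$. ∎

## 3. Stable pairs and cylindric partitions

In this section we write $\Phi_D^{65}$ as an integral over rational functions on $\mathbb P^1$. We locate zeros of its local factor, and we evaluate the integral when there are two cusps.

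### 3.1. The fixed loci of weight 65

Let $\Delta=\{0,2,3,\dots,11\}$. For $\pi\in\mathbb Z^\Delta$ and $n\in\mathbb Z$, put $|\pi|=\sum_j\pi_j$ and
$$
x_j=\pi_{j+2}-\pi_j\quad(j,j+2\in\Delta),\qquad y_j=\pi_{j+3}-\pi_j+n\,\mathbf 1(j\text{ odd})\quad(j,j+3\in\Delta).
$$
We call $\pi$ a *cylindric partition of twist $n$* if $\pi_0$ and all $x_j,y_j$ are non-negative. Summing over these, define
$$
w_n:=\sum_\pi q^{|\pi|},\qquad W:=\sum_{n\in\mathbb Z}w_nz^n .
$$
This counts lattice points in a rational cone, so it is a rational function of $q$ and $z$.

For $n\ge0$ the smallest partition is $\pi=0$. For $n<0$ the smallest one has $\pi_j=|n|$ for $j=6,8,9,10,11$, and $\pi_j=0$ otherwise. Hence $W$ is a unit of the complete local ring $\mathbb Q[[q,z,q^5z^{-1}]]$. We write
$$
\mathcal A:=\mathbb Q[[q,z,q^5z^{-1}]][q^{-1}],\qquad W^{-1}=\sum_ma_mz^m\in\mathcal A .
$$
Elements of $\mathcal A$ converge on the annulus $0<\operatorname{val}z<5$.

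Below we construct two more series $W'=\sum w_n'z^n$ and $\sum b_nz^n$ in $\mathcal A$, and an element $\kappa\in\mathbb Q(q)^*$. Fix $n\in\mathbb Z$ and distinct points of $\mathbb A^1$ marked by test curves. For $c\in\mathbb C(t)^*$ let $E=\operatorname{div}c+n\infty$, and set
$$
\lambda_p(c):=\begin{cases}w_{E(p)}&\text{if $p$ is unmarked},\\ w'_{E(p)}&\text{if $p$ is marked by }L,\\ b_{E(p)}+\kappa\,\mathbf 1(c(p)=u)&\text{if $p$ is marked by }K_u.\end{cases}
$$
Define
$$
\Xi_n:=w_0^2\int_{c\in\mathbb C(t)^*}\ \prod_{p\in\mathbb P^1}\frac{\lambda_p(c)}{w_0}\,de .\tag{6}
$$
Almost all factors in the product equal 1. The order of the integrand is at least $5\deg E_-$ minus a constant, so only functions $c$ of bounded degree contribute to each power of $q$.

**Proposition 3.1.** *Let $D=\operatorname{div}h+n\infty$. For distinct $p_1,\dots,p_l\notin\Sigma_D$ we have*
$$
\Phi^{65}_D(p_1,\dots,p_l)=\mathrm{const}+q^{\chi_D}\,\Xi_n ,
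$$
*where a cusp $K_u$ at $p_i$ on the left is replaced by $K_{uh(p_i)}$ on the right. The constant and the integer $\chi_D$ do not depend on the $p_i$. Moreover $W'$ is rational, and the coefficient of $z^{-1}$ in $W'/W$ is non-zero.*

*Proof.* For graded $(V,g)$ with $g$ of degree zero, localization lets us compute $\omega_K(V,g)$ using graded $J$ only. We may then take $\phi$ of degree zero. For a cusp we write $x=\sigma^2$, $y=\sqrt u\,\sigma^3$. The graded fractional ideals are then $\sigma^i\mathbb C[[\sigma]]$ and $\sigma^i\mathbb C[[\sigma^2,\sigma^3]]$ for $i\in\mathbb Z$. For the line they are $y^i\mathbb C[[y]]$.

**Step 1: Hilbert functions.** The ideal $I$ has the Hilbert function of a monomial ideal. The monomial ideal given by a partition $\mu$ of 11 has weight $\sum_i\mu_i(\mu_i+3i-4)$. This is at least 70 if $\mu_1\ge8$ or $\mu_1\le2$. The remaining weights, with partitions in decreasing lexicographic order, are:

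| $\mu_1$ | weights |
|---|---|
| 7 | 66, 63, 64, **65**, 72 |
| 6 | **65**, 60, 59, 60, 61, **65**, 75 |
| 5 | 61, 58, 59, 59, 58, 62, 62, 63, 70, 83 |
| 4 | 60, 59, 63, 60, 61, 62, 69, 66, 70, 80, 96 |
| 3 | **65**, 66, 67, 71, 81, 74, 75, 82, 95, 114 |

The partitions $(6,5)$ and $(3,3,3,2)$ have one monomial in each degree of $\Delta$. The partitions $(7,2,1,1)$ and $(6,2,1,1,1)$ have monomials of degrees $0,2,3,4,5,6,6,8,9,10,12$. The ideals with these two Hilbert functions are, respectively,
$$
(\alpha y^2-\alpha'x^3)+(\deg\ge12),\qquad(x^2y,\ xy^2,\ \alpha y^4-\alpha'x^6)+(\deg\ge13),\tag{7}
$$
with $(\alpha:\alpha')\in\mathbb P^1(\mathbb C(t))$. In the second case, $x^2y\in I$ forces $x^5\notin I$, so the relation in degree 8 must be $xy^2$.

**Step 2: Ideals contributing a constant or zero.** For fixed $I$, a graded pair is an independent choice of lattices at the points of $\mathbb P^1$. If $I$ is monomial, these local choices are the same at every point outside $\Sigma_D$. So the contribution of $I$ is independent of the $p_i$.

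On the non-monomial locus of the second family in (7), let $\mathbb C^*$ act by rescaling the single map $x:G_{10}(D_x)\to G_{12}$. This respects $xy=yx$ because $G_7=G_{15}=0$. It has no fixed points, since it rescales $\alpha/\alpha'$.

This action also preserves the factors $\omega$. For the line, the rescaled map enters only through the condition $\phi\circ x=0$. For a cusp, a fitting $J$ contains $x^2y$ and hence $\sigma^{12}$, so the rescaled map does not enter at all. Thus this locus contributes zero.

**Step 3: The main family.** There remain the ideals $(y^2-cx^3)+(\deg\ge12)$ with $c\in\mathbb C(t)^*$. At $p\in\mathbb P^1$, with local parameter $\tau$, use the fibre coordinates $x'=\tau^{-D_x(p)}x$ and $y'=\tau^{-D_y(p)}y$. The relation becomes $y'^2=c\,\tau^{D(p)}x'^3$.

The stalk of the line bundle $G_j$ is generated by $\tau^{-\pi_j}x'^{j/2}$ for even $j$, and by $\tau^{-\pi_j}x'^{(j-3)/2}y'$ for odd $j$. With twist $\operatorname{ord}_pc+D(p)$, the section vanishes to order $\pi_0$, and the maps $x',y'$ on $G_j$ vanish to orders $x_j,y_j$. So the local choices are exactly the cylindric partitions of this twist. Moreover $\chi(G)=\chi_D+\sum_p|\pi^p|$, with $\chi_D$ depending only on $D$.

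We integrate over the pairs with given $c$ and then substitute $ch$ for $c$. This gives (6), where the factor $w_0^2$ comes from $e(\mathbb P^1)=2$. It remains to compute the factors $\sum_\pi q^{|\pi|}\omega_K$ at the marked points.

**Step 4: A cusp.** Given a graded $J$, let $\Lambda$ be the set of $j$ in the semigroup $\langle2,3\rangle$ with $\sigma^j\notin J$. If $\Lambda$ is empty, then $J$ always fits.

Otherwise, $\phi$ must be non-zero on $x^ay^bg$ whenever $2a+3b\in\Lambda$. This requires $\Lambda\subset\Delta$, $\pi_0=0$, and the vanishing of every $x_j$ and $y_j$ joining two elements of $\Lambda$. These conditions determine $\phi$, which is zero in degrees outside $\Lambda$.

If $6\notin\Lambda$, the resulting $\phi$ is a homomorphism. If $6\in\Lambda$, the conditions force the twist to be zero, and $\phi$ is a homomorphism exactly when $c(p)=u$.

The ideals with $6\notin\Lambda$ therefore contribute a term $b_n$ depending only on the twist $n$. The finitely many with $6\in\Lambda\subset\Delta$ contribute $\kappa\,\mathbf 1(c(p)=u)$. Here $\kappa$ is a finite sum of lattice point series of cones, multiplied by powers of $q$. It is rational and independent of $u$. It is non-zero because $J=\sigma^7\mathbb C[[\sigma]]$, $\pi=0$ contributes and all coefficients are non-negative.

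**Step 5: The line.** The ideal $y^i\mathbb C[[y]]$ has index $-i$. It always fits for $i\le0$ and never fits for $i\ge5$. For $i=1,2,3,4$, it fits if and only if the first $i$ of the following conditions hold:
$$
\pi_0=0;\qquad y_0=0;\qquad y_3=0<x_4;\qquad y_6=0<x_7 .
$$
This defines a rational series $W'\in\mathcal A$.

The first three conditions together force the twist to be negative. So $\operatorname{val}w'_n\ge-2$ for $n\ge0$. Also $\operatorname{val}w'_{-n}\ge5n-4$ for $n\geq 1$. The smallest partition of twist $-1$ satisfies all four conditions, so $\operatorname{val}w'_{-1}=1$.

We have $\operatorname{val}a_0=0$ and $\operatorname{val}a_m\ge5\max(0,-m)$. In the sum $\sum_nw'_na_{-1-n}$, the term $n=-1$ thus has order 1, and all other terms have order at least 3. So the sum is non-zero. ∎

### 3.2. Zeros of the local factor

As a rational function of $z$, $W$ has neither zeros nor poles on $0<\operatorname{val}z<5$. Call a point $z\ne0,\infty$ *outer* if $\operatorname{val}z\le0$, and *inner* if $\operatorname{val}z\ge5$.

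**Proposition 3.2.** *The function $W$ has an outer zero and an inner zero.*

*Proof.* Imposing $\pi_0=0$ multiplies $W$ by $1-q^{11}$, so we impose it throughout this proof.

**Step 1: The rays of the cone.** The 17 forms $x_j,y_j$ determine $(\pi,n)$. The linear relations among them are generated by
$$
x_j+y_{j+2}=y_j+x_{j+3}\qquad(j=0,2,3,4,5,6).
$$
These say that $(x_j,y_j)$ is a flow, conserved at the numbered vertices, in the directed graph with vertices $\mathsf B,\mathsf T,0,2,3,4,5,6$ and arcs
$$
\begin{gathered}
x_0:\mathsf B\to0,\quad x_2:\mathsf B\to2,\quad x_4:\mathsf B\to4,\quad x_3:0\to3,\quad x_5:2\to5,\quad x_6:3\to6,\\
x_7:4\to\mathsf T,\quad x_8:5\to\mathsf T,\quad x_9:6\to\mathsf T,\quad y_0:0\to\mathsf B,\quad y_3:3\to\mathsf B,\\
y_2:2\to0,\quad y_4:4\to2,\quad y_5:5\to3,\quad y_6:6\to4,\quad y_7:\mathsf T\to5,\quad y_8:\mathsf T\to6 .
\end{gathered}
$$
The twist $n=y_0+y_3-x_0-x_2-x_4$ is the net flow into $\mathsf B$, and
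$$
|\pi|=5x_0+4x_2+3x_4+2x_6+x_8+5y_0+4x_3+3x_5+2x_7+x_9 .
$$
The rays of the cone of non-negative flows are generated by directed cycles ($n=0$), simple paths from $\mathsf T$ to $\mathsf B$ ($n=1$), and simple paths from $\mathsf B$ to $\mathsf T$ ($n=-1$). We list the paths by their intermediate vertices, with $|\pi|$ in brackets.

- From $\mathsf T$ to $\mathsf B$: 53 [0], 64253 [3], 64203 [4], 6420 [5], 536420 [7].
- From $\mathsf B$ to $\mathsf T$: 4 [5], 425 [7], 25 [8], 42536 [9], 42036 [10], 2536 [10], 25364 [11], 2036 [11], 20364 [12], 036 [12], 0364 [13], 036425 [15].

Every pole of $W$ at $z\neq0,\infty$ has the form $q^{|\pi|}z^n=1$ for one of these paths.

**Step 2: Residues.** Brion's theorem says that the lattice point series of a rational polyhedron without lines equals, as a rational function, the sum of the series of the tangent cones at its vertices ([Brn], [Bar, Ch. VIII]). Apply it to the slices of our cone with fixed twist, using a separate variable for each $\pi_j$, and sum over the twists.

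Suppose the path $\gamma$ is the only ray with its values of $(|\pi|,n)$. We may then specialize all the variables to $q$ in its residue, which gives
$$
(1-q^{|\pi|}z^n)\,W\big|_{q^{|\pi|}z^n=1}=\sigma_\gamma(q).
$$
Here $\sigma_\gamma$ is the series of the cone of twist zero in which the inequalities belonging to the arcs of $\gamma$ are dropped.

Let $\mathsf Q_\gamma$ be the quiver on $\Delta$ with arrows $x_j:j\to j+2$ and $y_j:j\to j+3$, omitting those that occur in $\gamma$. An arrow whose removal separates $i$ vertices from $0$ contributes a factor $(1-q^{\pm i})^{-1}$ to $\sigma_\gamma$. The sign is negative when the arrow points towards $0$.

If every undirected cycle of $\mathsf Q_\gamma$ consists of vertices reachable from $0$, then $\sigma_\gamma$ is a product of such factors and a power series with constant term 1. In particular it is non-zero. This applies in the following cases.

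- For 53 and 4, every vertex is reachable from $0$.
- For 64253 and 42536, the only cycle is the square on $0,2,3,5$.
- For 425, the cycles lie in the three squares on $\{0,2,3,5\}$, $\{3,5,6,8\}$ and $\{6,8,9,11\}$.

So $W$ has outer poles at $z=1,q^{-3}$ and inner poles at $z=q^5,q^7,q^9$.

For the paths 536420 and 036425 the quivers are, respectively,
$$
\begin{gathered}
0\to2\to4\to6\leftarrow3\to5\to7\to9\to11\leftarrow8\to10,\\
0\to3\to6\leftarrow4\leftarrow2\to5\to8\to11\leftarrow9\leftarrow7\to10 .
\end{gathered}
$$
Since $\operatorname{val}(1-q^{-i})^{-1}=i$, we obtain
$$
\operatorname{val}\,(1-q^7z)W\big|_{z=q^{-7}}=7+2=9,\qquad\operatorname{val}\,(1-q^{15}/z)W\big|_{z=q^{15}}=8+7+3+2=20 .\tag{8}
$$

**Step 3: Comparing orders.** Factor
$$
W=c\,z^k\prod(1-\alpha z)^{\pm1}\prod(1-\alpha'/z)^{\pm1},
$$
with $\operatorname{val}\alpha\ge0$ and $\operatorname{val}\alpha'\ge5$. Since $\operatorname{val}W=0$ on the whole annulus, $k=0$ and $\operatorname{val}c=0$.

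At $z=q^{-7}$ the second product has order zero. If there were no outer zero, the poles at $1$ and $q^{-3}$ would make the first order in (8) at least $7+4=11$.

At $z=q^{15}$ the first product has order zero. If there were no inner zero, the poles at $q^5,q^7,q^9$ would make the second order in (8) at least $10+8+6=24$. Both conclusions contradict (8). ∎

### 3.3. The case of two cusps

Let $p,p',s_1,\dots,s_l\in\mathbb A^1$ be distinct. Mark $p$ by $K_u$ and $p'$ by $K_{u'}$. At $s_i$ we allow any factor $\lambda_{s_i}(c)=w^{(i)}_{E(s_i)}$ with $W^{(i)}=\sum_mw_m^{(i)}z^m\in\mathcal A$. Write
$$
W^{(i)}/W=\sum_mr_{i,m}z^m,\qquad\psi(s)=\frac{p-s}{p'-s}.
$$

**Proposition 3.3.** *In this situation,*
$$
\Xi_n=\mathrm{const}+\kappa^2\sum_{m_1+\dots+m_l=n}r_{1,m_1}\cdots r_{l,m_l}\ \mathbf 1\Big(\prod_i\psi(s_i)^{m_i}=\frac u{u'}\Big),
$$
*where the constant is independent of the points and of $u,u'$.*

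*Proof.* Expand the two cusp factors in (6).

The term containing neither $\kappa$ is invariant under the free action $c\mapsto\lambda c$, so it integrates to zero. In a term containing one $\kappa$, the function $c$ is normalized at one point. It is therefore the same as a divisor of degree $n$ avoiding that point. Stratify these divisors by their multiplicities at marked and unmarked points. The Euler characteristics of the strata do not depend on where the marked points lie, so these terms are constant.

For the $\kappa^2$ term, use $\psi$ to identify $\mathbb P^1\setminus\{p,p'\}$ with $\mathbb C^*$, and extend $\psi$ multiplicatively to divisors. Since $\psi(\infty)=1$, we have $c(p)/c(p')=\psi(E)$. So we are integrating over divisors $E$ on $\mathbb C^*$ with $\deg E=n$ and $\psi(E)=u/u'$. Put
$$
F(d,\xi):=\int_{\deg E=d,\ \psi(E)=\xi}\ \prod_{s\in\mathbb C^*}\frac{w_{E(s)}}{w_0}\,de .
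$$
Substitute $w^{(i)}_k=\sum_mr_{i,m}w_{k-m}$ and translate $E$ by $-\sum_im_is_i$. The $\kappa^2$ term becomes
$$
\kappa^2\sum_{m\in\mathbb Z^l}\ \prod_ir_{i,m_i}\cdot F\Big(n-\sum_im_i,\ \frac u{u'}\prod_i\psi(s_i)^{-m_i}\Big).
$$
All series involved lie in $\mathcal A$ and the total degree is fixed. Hence this sum is finite modulo any power of $q$.

Rotation by $\lambda\in\mathbb C^*$ multiplies $\psi(E)$ by $\lambda^d$. For $d\ne0$, $F(d,\xi)$ is therefore independent of $\xi$. For $d=0$, rotation preserves the domain of integration, and the only fixed divisor is $E=0$. So $F(0,\xi)=\mathbf 1(\xi=1)$, and the formula follows. ∎

## 4. Diophantine calculation

By Proposition 2.2, it remains to show that $\Theta_f(\rho^k)$ is an admissible constant.

Let $\Bbbk\subset\mathbb Q((q))$ be the set of admissible constants which are algebraic over $\mathbb Q(q)$. It is a $\mathbb Q(q)$-algebra of algebraic elements, hence a field. Admissible functions can be multiplied by elements of $\Bbbk$. By partial fractions, every coefficient of a rational function in $\mathcal A$ is algebraic over $\mathbb Q(q)$.

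### 4.1. Constructible sets

**Lemma 4.1.** *The indicator of every constructible subset of $\mathbb A^N$ defined over $\overline{\mathbb Q}$ is admissible.*

*Proof.* We apply Propositions 3.1 and 3.3 in two cases, both with $K_1$ at $p$ and $K_{-1}$ at $p'$.

First take no further marked point, $n=0$ and $h=(t-1)/(t+1)$. The condition $h(p)=-h(p')$ says that $pp'=1$. So on its domain,
$$
\Phi^{65}_D(p,p')=\mathrm{const}+q^{\chi_D}\kappa^2\,\mathbf 1(pp'=1).
$$
Next take $L$ at a third point $s$, with $n=-1$ and $h=1$. Then on its domain,
$$
\Phi_D^{65}(p,p',s)=\mathrm{const}+q^{\chi_D}\kappa^2r\,\mathbf 1(p+p'=2s),
$$
where $r\ne0$ is the coefficient of $z^{-1}$ in $W'/W$.

In both cases the domain is a Boolean combination of conditions $s_j=a$ and $s_j=s_{j'}$, so its indicator is admissible. Evaluating at suitable points shows that the additive constant is admissible and that the coefficient of the indicator lies in $\Bbbk^*$. We subtract the constant and divide by the coefficient. We then add the omitted solutions, which are $p=p'=\pm1$ in the first case and $p=p'=s$ in the second. Thus $\mathbf 1(pp'=1)$ and $\mathbf 1(p+p'=2s)$ are admissible.

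Maps whose graphs have admissible indicator are closed under composition, by integrating over the intermediate values. They include constants, inversion, $(a,b)\mapsto(a+b)/2$ and $(a,b)\mapsto2a-b$. Hence they include addition and subtraction. They include squaring, because
$$
a^2=\big(a^{-1}-(a+1)^{-1}\big)^{-1}-a\qquad(a\ne0,-1)
$$
and the two exceptional values can be added separately. By polarization they include multiplication, and so all polynomials over $\overline{\mathbb Q}$. Boolean operations finish the proof. ∎

Extend functions on locally closed subsets of affine space by zero. Multiplying by the indicator of a graph and integrating, we see that admissibility is preserved by pull-back and push-forward along morphisms defined over $\overline{\mathbb Q}$.

### 4.2. Exponentiation

In the functions $\Phi_D^{65}$ the cusp parameters are fixed. We first turn them into variables. Let
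$$
\mathcal U=\{(p,u)\in\mathbb A^4\times(\mathbb C^*)^4:\ p_1,\dots,p_4\text{ distinct}\},
$$
and let $\Xi_n(p,u)$ be the integral (6) with $K_{u_i}$ at $p_i$.

**Lemma 4.2.** *For every $n$ there is a point $o\in\mathcal U$ such that $\Xi_n-\Xi_n(o)$ is admissible on $\mathcal U$.*

*Proof.* Regard $c$ as a rational section of $\mathcal O(n)$ and $u_i$ as a vector in its fibre over $p_i$. Then $\Xi_n$ is invariant under the action of $\mathsf G=\mathrm{SL}_2\times\mathbb C^*$, wherever this action is defined on $\mathcal U$. The tangent space to an orbit consists of the vectors
$$
\delta p_i=\xi(p_i),\qquad\delta\log u_i=\tfrac n2\,\xi'(p_i)+\lambda,
$$
with $\xi$ a polynomial of degree $\le2$ and $\lambda\in\mathbb C$.

For $h\in\overline{\mathbb Q}(t)^*$, let $\mathcal U_h\subset\mathcal U$ be the fourfold $\{u_i=i\,h(p_i),\ i=1,\dots,4\}$. By Proposition 3.1 for the cusps $K_1,\dots,K_4$, the restriction of $\Xi_n$ to $\mathcal U_h$ is admissible up to an additive constant.

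Given a point of $\mathcal U(\overline{\mathbb Q})$, we can choose $h$ so that $\mathcal U_h$ passes through it, with arbitrary values $\ell_i=h'(p_i)/h(p_i)$. The action map $\mathsf G\times\mathcal U_h\dashrightarrow\mathcal U$ is étale there if the system
$$
\ell_i\,\xi(p_i)-\tfrac n2\,\xi'(p_i)-\lambda=0\qquad(i=1,\dots,4)
$$
has only the zero solution. This holds for general $\ell_i$, because the coefficient of $\ell_1\ell_2\ell_3$ in its determinant is, up to sign, a Vandermonde determinant.

By quasi-compactness, $\mathcal U$ is covered by the images of finitely many étale maps $\Psi$, each defined on an open subset of some $\mathsf G\times\mathcal U_h$. Choose a $\overline{\mathbb Q}$-point $o$ lying in all these images.

Each $\Xi_n\circ\Psi$ is admissible up to a constant. Subtracting its value at a preimage of $o$ shows that $(\Xi_n-\Xi_n(o))\circ\Psi$ is admissible. Now push forward, sum over the maps $\Psi$, and divide by the total number of preimages. This number is a positive constructible function, so the division is allowed by Lemma 4.1. ∎

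**Proposition 4.3.** *There are a non-zero $\rho\in\Bbbk$ with $\operatorname{val}\rho>0$ and an admissible function $\mathcal E$ on $\mathbb A^2$ such that*
$$
\mathcal E(s,u)=\sum_{m\ge1}\rho^m\,\mathbf 1(u=s^m)\qquad\text{whenever }|s|>1 .
$$

*Proof.* Call a sequence $(A_m)_{m\in\mathbb Z}$ in $\Bbbk$ *good* if some admissible function equals $\sum_mA_m\mathbf 1(u=s^m)$ for $|s|>1$. Good sequences form a $\Bbbk$-vector space. They are closed under termwise products, and under shifts by the substitution $u\mapsto su$. They include all finitely supported sequences, by Lemma 4.1.

**Step 1: For each $n$, the sequence $A_m=a_ma_{n-m}$ is good.** Integrate the function of Lemma 4.2 over $(u_3,u_4)\in(\mathbb C^*)^2$. Since $e(\mathbb C^*)=0$, the constant $\Xi_n(o)$ disappears. For the same reason, the cusp factors at $p_3$ and $p_4$ become $\kappa\,\mathbf 1(E(p_i)=0)$.

Apply Proposition 3.3 with $(p,p',s_1,s_2)=(p_1,p_2,p_3,p_4)$ and $W^{(1)}=W^{(2)}=\kappa$. We find that
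$$
\mathrm{const}+\kappa^4\sum_ma_ma_{n-m}\,\mathbf 1\big(\psi(p_3)^m\psi(p_4)^{n-m}=u_1/u_2\big)
$$
is admissible. Fix $p_1,p_2,p_4$ with $\psi(p_4)=-1$. Substitute $\psi(p_3)=-s$, $u_1=(-1)^nu$ and $u_2=1$, for $s\ne0,\pm1$ and $u\ne0$. The condition becomes $u=s^m$.

Evaluation at $(s,u)=(2,3)$ shows that the constant is admissible, so we can remove it. Evaluation at $(2,2^m)$ shows that $A_m$ is admissible, and hence that $A_m\in\Bbbk$.

**Step 2: The tails of the sequence.** Let $\alpha_i^{-1}$ be the outer zeros of $W$ and $\alpha_j'$ its inner zeros. Both sets are non-empty by Proposition 3.2. By partial fractions, for $m\gg0$,
$$
a_m=\sum_iP_i(m)\,\alpha_i^m,\qquad a_{-m}=\sum_jP_j'(m)\,\alpha_j'^{\,m},
$$
with non-zero polynomials $P_i,P_j'$.

Hence $a_m\ne0$ for infinitely many $m>0$, and runs of consecutive zeros among the $a_{-m}$ have bounded length. So we can choose $n$ such that $A_m\ne0$ for infinitely many $m>0$.

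For $m\gg0$, the sequence $A$ satisfies a linear recurrence with characteristic roots among the $\alpha_i\alpha_j'$. These roots have positive order. For $m\ll0$, it satisfies one with roots among the $(\alpha_i\alpha_j')^{-1}$, which have negative order. The two minimal recurrences have coefficients in $\Bbbk$, since the terms of $A$ do.

**Step 3: Extracting a geometric sequence.** Apply to $A$ the polynomial in the shift operator given by the minimal recurrence for $m\ll0$. The result $B$ is good and vanishes for $m\ll0$. The two sets of roots are disjoint. So for $m\gg0$, $B$ is a non-zero linear recurrence sequence whose roots have positive order.

Let $d$ be its minimal order, and let $\rho\in\Bbbk$ be the product of its $d$ characteristic roots. The Hankel determinants
$$
H_m=\det(B_{m+i+j})_{0\le i,j<d}
$$
form a good sequence which vanishes for $m\ll0$. For $m\gg0$ they are non-zero by minimality of $d$. They satisfy $H_{m+1}=\rho H_m$ there, because $\rho$ is the determinant of the companion matrix. After scaling $H$ and correcting finitely many terms, we see that $\rho^m\mathbf 1(m\ge1)$ is good. ∎

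### 4.3. Proof of Theorem 1.1

Write $f=\sum_\alpha f_\alpha t^\alpha$, where the sum is over the monomials of $f$. Introduce variables $v_1,\dots,v_N$ and the product $\prod_i\mathcal E(3,v_i)$. It vanishes unless $v_i=3^{m_i}$ with all $m_i\ge1$, and it then equals $\rho^{m_1+\dots+m_N}$.

Suppose that $v_i=3^{m_i}$ and $s=2^a$ with $a\ge1$. Then
$$
\mathcal E(s,s')\,\mathcal E(3s,s'v_i)=\rho^{2m_i}\,\mathbf 1(s'=s^{m_i}).\tag{9}
$$
Indeed, the first factor requires $s'=2^{am'}$, and the second requires $2^{am'}3^{m_i}=(3\cdot2^a)^{m''}$. By unique factorization, $m''=m_i=m'$.

For each $\alpha$, start from the constant $2$ and apply (9) a total of $\alpha_i$ times for each $i$. Use a new variable $s'$ each time. The last value in this chain is forced to be $y_\alpha=2^{m^\alpha}$.

Multiply all these factors together, and multiply further by the admissible function
$$
\mathbf 1\Big(\prod_{f_\alpha>0}y_\alpha^{f_\alpha}=\prod_{f_\alpha<0}y_\alpha^{-f_\alpha}\Big).
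$$
The resulting function has exactly one point of support for each positive solution $m$ of $f=0$. Its value there is $\prod_i\rho^{k_im_i}$, where $k_i=1+2\sum_\alpha\alpha_i\le k$.

Finally multiply by $\prod_i\mathcal E(3,v_i)^{k-k_i}$ and integrate over all the variables. The result is the admissible constant $\Theta_f(\rho^k)$, and Proposition 2.2 gives the required identity.

Admissible expressions for $\mathcal E$ and for the graph of multiplication can be fixed once and for all. From them, the expression above is computable from $f$ and $k$. So are $X$, the $\beta_i$ and the $R_i$, again by Proposition 2.2. ∎

## References

[AJ] R. Anderson and D. Joyce, *The Pandharipande–Thomas rationality conjecture for superpositive curve classes on projective complex 3-manifolds*, arXiv:2604.05664.

[Bar] A. Barvinok, *A Course in Convexity*, Grad. Stud. Math. 54, AMS, 2002.

[BB] P. Belkale and P. Brosnan, *Matroids, motives, and a conjecture of Kontsevich*, Duke Math. J. 116 (2003).

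[BRV] D. Bejleri, D. Ranganathan and R. Vakil, *Motivic Hilbert zeta functions of curves are rational*, arXiv:1710.04198.

[Bri] T. Bridgeland, *Hall algebras and curve-counting invariants*, J. Amer. Math. Soc. 24 (2011).

[Brn] M. Brion, *Points entiers dans les polyèdres convexes*, Ann. Sci. École Norm. Sup. 21 (1988).

[DHS] D.-E. Diaconescu, Z. Hua and Y. Soibelman, *HOMFLY polynomials, stable pairs and motivic Donaldson–Thomas invariants*, arXiv:1202.4651.

[GeK] I. Gessel and C. Krattenthaler, *Cylindric partitions*, Trans. Amer. Math. Soc. 349 (1997).

[GK] A. Gholampour and M. Kool, *Higher rank sheaves on threefolds and functional equations*, Épijournal Géom. Algébrique 3 (2019), Art. 17.

[LQ] W.-P. Li and Z. Qin, *On the Euler numbers of certain moduli spaces of curves and points*, Comm. Anal. Geom. 14 (2006), arXiv:math/0508132.

[LR] L. Lipshitz and L. A. Rubel, *A gap theorem for power series solutions of algebraic differential equations*, Amer. J. Math. 108 (1986).

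[Mat] Yu. Matiyasevich, *Enumerable sets are Diophantine*, Dokl. Akad. Nauk SSSR 191 (1970).

[Mau] D. Maulik, *Stable pairs and the HOMFLY polynomial*, Invent. Math. 204 (2016).

[MNOP] D. Maulik, N. Nekrasov, A. Okounkov and R. Pandharipande, *Gromov–Witten theory and Donaldson–Thomas theory I, II*, Compos. Math. 142 (2006).

[Mon] S. Monavari, *Double nested Hilbert schemes and the local stable pairs theory of curves*, Compos. Math. 158 (2022).

[ORV] A. Okounkov, N. Reshetikhin and C. Vafa, *Quantum Calabi–Yau and classical crystals*, in: The Unity of Mathematics, Progr. Math. 244, 2006.

[PT] R. Pandharipande and R. P. Thomas, *Curve counting via stable pairs in the derived category*, Invent. Math. 178 (2009).

[ST] J. Stoppa and R. P. Thomas, *Hilbert schemes and stable pairs: GIT and derived category wall crossings*, Bull. Soc. Math. France 139 (2011), arXiv:0903.1444.

[Tod1] Y. Toda, *Generating functions of stable pair invariants via wall-crossings in derived categories*, Adv. Stud. Pure Math. 59 (2010).

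[Tod2] Y. Toda, *Curve counting theories via stable objects I. DT/PT correspondence*, J. Amer. Math. Soc. 23 (2010).

[Tou] J.-C. Tougeron, *Idéaux de fonctions différentiables I*, Ann. Inst. Fourier 18 (1968).

[Vak] R. Vakil, *Murphy's law in algebraic geometry: badly-behaved deformation spaces*, Invent. Math. 164 (2006).
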